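\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\bD}{\overline{D}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\sech}{sech}

\title{\large\bf Gaussian sequences and the widths of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $p$-widths of a closed surface are a nonlinear analogue of its
Laplace eigenvalues. We determine all of them for every flat torus
$\R^2/\Lambda$: the $p$-width is the least half-perimeter of an
origin-symmetric lattice polygon containing at least $p+1$ points of
$\Lambda$. As a consequence, the Weyl law for the widths holds on flat
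tori with remainder $O(p^{-1/6})$. The proof describes multi-solitons
of the elliptic sine-Gordon equation by finitely supported measures, as
in S.~Taniguchi's work on reflectionless potentials. It shows that a solution of
bounded rescaled energy on a large torus is locally exponentially close
to a multi-soliton, and that its interfaces have multiplicity one. Its
Morse index plus nullity is then bounded by a count of lattice points.
\end{abstract}

\section{Introduction}\label{sec:1}

Let $\Lambda$ be a lattice in $\R^2$, $T=\R^2/\Lambda$, and $|T|$ the
area of $T$. The space of mod $2$ boundary $1$-cycles in $T$ has the
cohomology of $\R P^\infty$. A $p$-sweepout is a continuous family of
such cycles, without concentration of mass, on which the $p$-th power of
the generator does not vanish. The $p$-width $\omega_p(T)$ is the
infimum, over all $p$-sweepouts, of the largest length in the family.
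Let $\mathcal{P}$ be the set of convex hulls $Z$ of finite subsets of
$\Lambda$ such that $Z=-Z$. For $Z\in\mathcal{P}$, put
$$
 N(Z)=\#(Z\cap\Lambda),\qquad \ell(Z)=\tfrac12\,\mbox{perimeter}(Z),
$$
where $\ell(Z)$ is the length of $Z$ if $Z$ is a segment.

The widths of a Riemannian manifold were introduced by M.~Gromov
\cite{gromov} and studied by L.~Guth \cite{guth}. Y.~Liokumovich,
F.~Marques and A.~Neves \cite{lmn} proved that they obey a Weyl law.
O.~Chodosh and C.~Mantoulidis \cite{cm} showed that the widths of a
closed surface are sums of lengths of closed geodesics. They also found
that $\omega_p=2\pi\lfloor\sqrt p\rfloor$ for the round sphere, and
hence that the Weyl constant of surfaces is $\sqrt\pi$. The projective
plane was treated in \cite{mk}, and the first few widths of some flat
polygons in \cite{cc}. To our knowledge, the whole sequence has not been
determined for any orientable surface of positive genus. The first aim
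of this paper is to determine it for all flat tori:
$$
 \omega_p(T)=\min\{\ell(Z)\,|\,Z\in\mathcal{P},\ N(Z)\ge p+1\}.
$$
See Theorem~\ref{thm.width} and Corollaries~\ref{cor.square} and
\ref{cor.weyl}.

The difficult half of this formula is the lower bound. As in \cite{cm},
we approximate the widths by critical values for the equation
\begin{equation}\label{eq.sg}
 \Delta u+\sin u=0,\qquad |u|<\pi,
\end{equation}
on $T_R=\R^2/R\Lambda$ with $R\to\infty$. The index and the number of
crossings of min-max geodesics were bounded from above in terms of $p$
in \cite{mss1,mss2}. We need an estimate in the other direction, namely
a bound for $p$ in terms of the geodesics. The second aim of this paper
is to prove such an estimate. We shall see that the interfaces of
solutions of (\ref{eq.sg}) converge with multiplicity one, and that the
Morse index plus the nullity is at most the number of limiting geodesics
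plus the number of their crossings. See Theorem~\ref{thm.index}.

The description of multi-solitons by finitely supported measures is
suggested by S.~Taniguchi \cite{taniguchi}. N.~Ikeda and
Taniguchi \cite{it} had expressed reflectionless potentials as
$$
 4\Bigl(\frac{d}{dx}\Bigr)^2\log
 \mathbf{E}\Bigl[\exp\Bigl(-\frac12\int_0^xX(y)^2dy\Bigr)\Bigr],
$$
where the covariance of the Gaussian process $X$ is linear in a finitely
supported measure. The measure is the one of V.~Marchenko
\cite{marchenko}. Taniguchi showed that this correspondence is
one-to-one, and he controlled limits of potentials by estimating the
Gaussian processes. A similar formula holds for the multi-solitons of
(\ref{eq.sg}), with stationary
Gaussian sequences in place of his compound Ornstein--Uhlenbeck
processes. A solution determines such a sequence at each point. An
energy bound makes the sequence predictable, with exponentially small
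error, from a bounded number of terms. Its spectral measure can then be
replaced by a finitely supported one, for which the solution is given by
a Gaussian integral. Since the number of atoms stays bounded, the
Brownian sheet of \cite{taniguchi} will not be needed.

In Sect.~\ref{sec:2} we recall the min-max theory and deduce the formula
for the widths from Theorem~\ref{thm.index}. Sect.~\ref{sec:3} deals
with the Gaussian sequences and the approximation by multi-solitons.
Theorem~\ref{thm.index} is stated and proved in Sect.~\ref{sec:4}.

\section{Widths of flat tori}\label{sec:2}

For a solution $u$ of (\ref{eq.sg}) on $T_R$, set
$$
 E(u)=\int_{T_R}\Bigl(\frac12|\nabla u|^2+1+\cos u\Bigr),
 \qquad L=-\Delta-\cos u .
$$
Let $\ind u$ and $\nul u$ be the numbers of negative and of zero
eigenvalues of $L$. The one-dimensional solution
$H(y)=4\arctan e^y-\pi$ has energy $\int H'^2dy=8$ per unit length. We
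use two known facts.

\smallskip\noindent
(W1) For every $p\ge1$ and all large $R$, there is a solution $u_R$ of
(\ref{eq.sg}) on $T_R$ such that
$$
 \ind u_R\le p\le\ind u_R+\nul u_R,\qquad
 \lim_{R\to\infty}\frac{E(u_R)}{8R}=\omega_p(T).
$$
The existence and the index bounds are due to P.~Gaspar and M.~Guaraco
\cite[Theorem~3.3]{gg}, and the limit to them and A.~Dey \cite{dey}. For
surfaces and for the present potential, see \cite[Sect.~2]{cm}; our $R$
is $1/\varepsilon$ there.

\smallskip\noindent
(W2) If $V$ is a $(p+1)$-dimensional space of real finite sums of
Laplace eigenfunctions, then the cycles $\partial\{f<0\}$,
$f\in V\setminus\{0\}$, form a $p$-sweepout \cite{bbh}.

\smallskip
Our main result is the following.

\begin{thm}\label{thm.width}
For every lattice $\Lambda$ and every $p\ge1$,
$$
 \omega_p(\R^2/\Lambda)=\min\{\ell(Z)\,|\,Z\in\mathcal{P},\ N(Z)\ge p+1\}.
$$
\end{thm}

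We shall use the following description of $\mathcal{P}$. Its elements
are exactly the sums $Z=\sum_{j=1}^n[-v_j/2,v_j/2]$, where the $v_j$ are
primitive vectors of $\Lambda$, repetitions being allowed, and
$\sum_jv_j\in2\Lambda$. By Pick's formula,
\begin{equation}\label{eq.pick}
 \ell(Z)=\sum_j|v_j|,\qquad
 N(Z)-1=n+\frac{\mbox{area}(Z)}{|T|}
       =n+\sum_{i<j}\frac{|\det(v_i,v_j)|}{|T|}.
\end{equation}
This holds for segments as well. Since $N(Z)$ is odd, and by listing the
cases with $\ell(Z)\le4$, we obtain

\begin{cor}\label{cor.square}
Every flat torus satisfies $\omega_{2k-1}=\omega_{2k}$. For
$\Lambda=\mathbf{Z}^2$, the widths $\omega_2,\omega_4,\omega_6,\omega_8$
are $2$, $2\sqrt2$, $2+\sqrt2$, $4$.
\end{cor}

On the sphere, the remainder in the Weyl law does not tend to zero. On
flat tori it does.

\begin{cor}\label{cor.weyl}
$\omega_p(T)=\sqrt{\pi|T|p}+O(p^{-1/6})$ as $p\to\infty$.
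\end{cor}

\begin{proof}
The disc of radius $r$ about the origin contains
$\pi r^2/|T|+O(r^{2/3})$ points of $\Lambda$, by the classical estimate
for lattice points in ellipses. Their convex hull has $\ell\le\pi r$.
This gives the upper bound.

For the lower bound, let $Z\in\mathcal{P}$ have sides $\pm m_iv_i$, with
$v_i$ primitive and pairwise non-parallel, and write $\ell=\ell(Z)$. Let
$g+\ell/\pi$ be the support function of $Z$. Then $g$ has only even
nonzero frequencies, so that
$$
 \frac{\ell^2}{\pi}-\mbox{area}(Z)=\frac12\int_0^{2\pi}(g'^2-g^2)
 \ge\frac38\int_0^{2\pi}g'^2\ge\frac38\int_0^{2\pi}Y^2,
$$
where $Y$ is the primitive of $g''+g$ with mean zero. The function $Y$
has slope $-\ell/\pi$, and it jumps upward by the lengths of the sides.
Integrating $(Y^3)'$ over the circle, we get
$(3\ell/\pi)\int Y^2\ge\frac12\sum_im_i^3|v_i|^3$. Hence, by
(\ref{eq.pick}), for some $c>0$,
$$
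 N(Z)\le\frac{\ell^2}{\pi|T|}+1+\sum_i\bigl(m_i-c\,m_i^3|v_i|^3/\ell\bigr).
$$
A summand is positive only if $c|v_i|^3<\ell$, and is then at most
$(\ell/c|v_i|^3)^{1/2}$. Summing over the lattice, we obtain
$N(Z)\le\ell^2/(\pi|T|)+O(\ell^{2/3})$, and the lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.width}]
The upper bound adapts the polynomial sweepouts of \cite{gromov,guth}.
Let $Z\in\mathcal{P}$. The real functions in the span of
$\exp(2\pi i\det(v,x)/|T|)$, $v\in Z\cap\Lambda$, form a space $V$ of
dimension $N(Z)$. Let $f\in V\setminus\{0\}$, and let $\Gamma$ be its
zero set, with unit normal $\nu$. Take a primitive $w\in\Lambda$ and put
$e=w/|w|$. On a closed geodesic parallel to $w$, the function $f$ is a
trigonometric polynomial of degree at most
$\max_{v\in Z}|\det(v,w)|/|T|$. On all but finitely many of these
geodesics, the number of its zeros is at most twice this degree. The
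geodesics fill $T$ with transverse width $|T|/|w|$. Therefore
$$
 \int_\Gamma|\nu\cdot e|\le2\max_{v\in Z}|\det(v,e)|.
$$
By continuity this holds for all unit vectors $e$. Integrating in $e$
and using Cauchy's formula for the perimeter, we see that the length of
$\Gamma$ is at most $\ell(Z)$. By (W2), $\omega_p(T)\le\ell(Z)$ whenever
$N(Z)\ge p+1$.

For the lower bound, apply Theorem~\ref{thm.index} below to the
solutions in (W1). It yields primitive vectors $v_1,\dots,v_n$ with
$\sum v_j\in2\Lambda$,
$$
 \sum_j|v_j|\le\omega_p(T),\qquad
 p\le n+\sum_{i<j}|\det(v_i,v_j)|/|T|.
$$
By (\ref{eq.pick}), the corresponding $Z\in\mathcal{P}$ satisfies
$\ell(Z)\le\omega_p(T)$ and $N(Z)\ge p+1$.
\end{proof}

\section{Gaussian sequences}\label{sec:3}

We identify $\R^2$ with $\mathbf{C}$, write
$z\cdot\xi=\Re(z\bar\xi)$, and set $D=\partial_1-i\partial_2$,
$\bD=\partial_1+i\partial_2$. Thus $D\bD=\Delta$. From now on, $u=u_R$
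denotes a sequence of solutions of (\ref{eq.sg}) on $T_R$ with
\begin{equation}\label{eq.energy}
 R\to\infty,\qquad E(u_R)\le C_0R.
\end{equation}
The letters $c,C$ stand for positive constants independent of $R$, and
$e^{o(R)}$ for a positive quantity whose logarithm is $o(R)$.

\subsection{Prediction errors of a periodic solution}

We consider the system
\begin{equation}\label{eq.chain}
 Da_k=t_ka_{k+1},\qquad \bD a_k=-t_ka_{k-1},\qquad t_k=1-|a_k|^2.
\end{equation}
It consists of two flows of the Ablowitz--Ladik hierarchy. Its relation
to the two-dimensional Toda lattice and to the complex sine-Gordon
equation is known \cite{vek,bp}. If $u$ is any smooth function with
$|u|<\pi$, $a_0=\sin(u/2)$ and $a_1=Da_0/t_0$, then
\begin{equation}\label{eq.first}
 \bD a_1+t_1a_0=\frac{\Delta u+\sin u}{2\cos(u/2)}.
\end{equation}
In the next lemma, the bound on $a_1$ is L.~Modica's inequality
\cite{modica}.

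\begin{lem}\label{lem.chain}
There is a smooth solution $\{a_k\}_{k\in\mathbf{Z}}$ of
(\ref{eq.chain}) on $T_R$ with $a_0=\sin(u/2)$,
$a_{-k}=(-1)^k\bar a_k$ and $|a_k|<1$. Moreover, $\int_{T_R}t_k$ does
not depend on $k$.
\end{lem}

\begin{proof}
Suppose that $a=a_k$ and $b=a_{k+1}$ have been defined, that
$s=1-|a|^2>0$, and that $Da=sb$ and $\bD b=-ta$, where $t=1-|b|^2$. By
(\ref{eq.first}) this is the case for $k=0$. We have
\begin{equation}\label{eq.div}
 \bD(b\bar a)=s-t,
\end{equation}
whence $\int t=\int s>0$. From $\Delta b=-aDt-stb$ we get
$$
 \Delta t=2\Re(a\bar b\,Dt)+2st|b|^2-|Db|^2-t^2|a|^2 .
$$
At a negative minimum of $t$ the right side would be negative. Hence
$t\ge0$, and then $t>0$ by the strong maximum principle.

Put $a_{k+2}=Db/t$. Then $Dt=t(b\bar a-\bar ba_{k+2})$ and
$\Delta b=-t(b-a\bar ba_{k+2})$, so that
$$
 \bD a_{k+2}=\frac{\Delta b-a_{k+2}\bD t}{t}=-(1-|a_{k+2}|^2)\,b .
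$$
This completes the induction. The remaining equations follow by complex
conjugation.
\end{proof}

Set $h_{-1}=0$ and
$$
 h_k=-\log\bigl(t_0^{1/2}t_1\cdots t_k\bigr),\qquad k\ge0 .
$$
By Verblunsky's theorem \cite{simon}, for each $z$ the numbers
$a_1(z),a_2(z),\dots$ are the partial autocorrelations of a stationary
complex Gaussian sequence. If its variance is normalized to be
$\cos(u(z)/2)$, then $e^{-h_k(z)}$ is the mean square error in
predicting a term from the $k$ preceding ones. By (\ref{eq.chain}) and
(\ref{eq.div}),
\begin{equation}\label{eq.h}
 D\log t_k=a_k\bar a_{k-1}-a_{k+1}\bar a_k,\qquad
 Dh_k=a_{k+1}\bar a_k,\qquad \Delta h_k=t_k-t_{k+1}.
\end{equation}
In particular $|\nabla\log t_k|\le2$ and $|\nabla h_k|\le1$.

\begin{lem}\label{lem.predict}
There is $k_0$, depending only on $C_0$ and $\Lambda$, such that
$h_{k_0}\ge R$ on $T_R$ for all large $R$.
\end{lem}

\begin{proof}
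Let $M=\int t_0$. Since $2t_0=1+\cos u$, we have $M\le C_0R/2$.
Integration and summation by parts give
$$
 \sum_{k=0}^{k_0}\int|\nabla h_k|^2
 =\int h_{k_0}t_{k_0+1}-\sum_{k=0}^{k_0}\int(h_k-h_{k-1})t_k
 \le M\max h_{k_0}.
$$
Since $|\nabla h_k|^2=(1-t_k)(1-t_{k+1})\ge1-t_k-t_{k+1}$, the left side
is at least $(k_0+1)(R^2|T|-2M)$. Thus
$\max h_{k_0}\ge(k_0+1)R|T|/C_0$ for large $R$. The oscillation of
$h_{k_0}$ is at most $R$ times the diameter of $T$, so it suffices to
take $k_0$ large.
\end{proof}

\subsection{Representation of multi-solitons}

Let $K\ge1$. Take numbers $b_0^\circ\in(-1,1)$ and
$b_1^\circ,\dots,b_K^\circ\in\mathbf{C}$ with $|b_k^\circ|<1$ for $k<K$
and $|b_K^\circ|=1$. Put $b_{-k}^\circ=(-1)^k\overline{b_k^\circ}$ and
$\theta=-1/b_{-K}^\circ$. There is a unique probability measure
$\mu=\sum_\xi m_\xi\delta_\xi$ on the unit circle, with $2K$ atoms,
whose Verblunsky coefficients are $\theta b^\circ_{j-K+1}$,
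$0\le j\le2K-1$ \cite{simon}. With independent standard complex Gaussian
variables $W_\xi$, define
$$
 Y_k(z)=\sum_\xi\sqrt{m_\xi}\,\xi^ke^{z\cdot\xi/2}\,W_\xi,
 \qquad k\in\mathbf{Z}.
$$
This sequence is stationary, with spectral measure
$\mu_z=e^{z\cdot\xi}\mu(d\xi)$. Let $\tau_k(z)$ be the determinant of
the covariance matrix of $Y_0(z),\dots,Y_{k-1}(z)$. By the Cauchy--Binet
formula,
\begin{equation}\label{eq.heine}
 \tau_k(z)=\sum_{\#I=k}\ \prod_{\{\xi,\xi'\}\subset I}|\xi-\xi'|^2
           \prod_{\xi\in I}m_\xi e^{z\cdot\xi},
\end{equation}
where $I$ runs over sets of atoms. Let $\alpha_j(z)$ be the Verblunsky
coefficients of $\mu_z$, with $\alpha_{-1}=-1$, and set
$b_k(z)=\bar\theta\alpha_{k+K-1}(z)$ for $|k|\le K$.

A solution of (\ref{eq.sg}) on $\R^2$ is said to have $2K$ ends if,
outside a large disc, its zero set is asymptotic to $2K$ half-lines.

\begin{prop}\label{prop.gauss}
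(i) The functions $b_{\pm K}$ are constant, and the $b_k$ satisfy
(\ref{eq.chain}) for $|k|<K$, with $b_k(0)=b_k^\circ$. The function
$U=2\arcsin b_0$ is real and solves (\ref{eq.sg}) on $\R^2$.
\\
(ii) It holds that
\begin{equation}\label{eq.tau}
 \cos^2\frac U2=\Delta\log\tau_K,\qquad
 \cos\frac U2=\mbox{\rm const}\cdot\frac{\tau_{K+1}}{\tau_K}.
\end{equation}
(iii) The atoms of $\mu$ form antipodal pairs
$\pm\xi_1,\dots,\pm\xi_K$. The solution $U$ has $2K$ ends, two of them
orthogonal to each $\xi_j$.
\end{prop}

Let $X$ be the standard Gaussian vector in the subspace of $L^2(\mu)$ of
polynomials of degree less than $K$. Then the first identity in
(\ref{eq.tau}) reads
$$
 \cos^2\frac{U(z)}2=-\Delta\log\mathbf{E}\Bigl[\exp\Bigl(
 -\int(e^{z\cdot\xi}-1)|X(\xi)|^2\mu(d\xi)\Bigr)\Bigr].
$$
This is our counterpart of the formula of Ikeda and Taniguchi.

\begin{proof}
(i) The first part is the computation behind the Schur flow
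\cite{golinskii}. Let $\Phi_k$ be the monic orthogonal polynomials of
$\mu_z$, and $\Phi_k^*$ the reversed polynomials. Recall that
\begin{gather*}
 \xi\Phi_k=\Phi_{k+1}+\bar\alpha_k\Phi_k^*,\qquad
 \Phi_k(0)=-\bar\alpha_{k-1},\\
 \|\Phi_k\|^2=(1-|\alpha_{k-1}|^2)\|\Phi_{k-1}\|^2
 =\tau_{k+1}/\tau_k .
\end{gather*}
Differentiate the relations $\int\Phi_k\bar\xi^{\,j}d\mu_z=0$,
$0\le j<k$, using $D(z\cdot\xi)=\bar\xi$ and $\bD(z\cdot\xi)=\xi$. For
$1\le k\le2K-1$, this gives
$$
 D\Phi_k=-(1-|\alpha_{k-1}|^2)\Phi_{k-1},\qquad
 \bD\Phi_k=-\bar\alpha_k(1-|\alpha_{k-1}|^2)\Phi_{k-1}^* .
$$
Evaluating at $\xi=0$ and conjugating, we obtain (\ref{eq.chain}) for
$\alpha_0,\dots,\alpha_{2K-2}$, and hence for the $b_k$. The polynomial
$\Phi_{2K}$ vanishes on the atoms, so $\alpha_{2K-1}$ is constant.

The functions $(-1)^k\bar b_{-k}$ solve the same system and have the
same values at $0$. By uniqueness for ordinary differential equations
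along rays, they equal $b_k$. Thus $b_0$ is real, and $U$ solves
(\ref{eq.sg}) by (\ref{eq.first}).

(ii) For $0\le k\le2K-1$ we have
\begin{equation}\label{eq.norm}
 D\log\|\Phi_k\|^2=\frac{\int\bar\xi|\Phi_k|^2d\mu_z}{\|\Phi_k\|^2}
 =-\alpha_k\bar\alpha_{k-1}=-b_{k-K+1}\bar b_{k-K}.
\end{equation}
Apply $\bD$, use (\ref{eq.div}), and sum over $0\le k<K$. This gives
$\Delta\log\tau_K=1-b_0^2$. For $k=K$, the right side of
(\ref{eq.norm}) is $-b_0b_1=D\log\cos(U/2)$, which gives the second
identity.

(iii) By (\ref{eq.norm}) and the symmetry of the $b_k$, the product
$\|\Phi_0\|^2\|\Phi_{2K-1}\|^2$ is constant. Hence $\tau_1$ is a
constant multiple of $\tau_{2K-1}/\tau_{2K}$. By (\ref{eq.heine}), these
two functions are positive combinations of the $e^{z\cdot\xi}$ and of
the $e^{-z\cdot\xi}$, respectively. So the set of atoms is symmetric.

In a thin sector around a ray orthogonal to $\xi_j$, two terms of
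$\tau_K$ dominate the others exponentially. They differ by the exchange
of $\xi_j$ and $-\xi_j$. Outside these $2K$ sectors a single term
dominates. Thus, up to exponentially decaying errors, $\cos^2(U/2)$
equals $\sech^2(z\cdot\xi_j+\mbox{const})$ in the sectors and $0$
outside them. The translates of $U$ along each ray therefore converge in
$C^1_{\rm loc}$ to $\pm H(z\cdot\xi_j+\mbox{const})$, which proves
(iii).
\end{proof}

We can now replace the Gaussian sequence of $u$ by one with finitely
supported spectral measure.

\begin{thm}\label{thm.approx}
After passing to a subsequence, for every $x\in T$ there are an integer
$K=K(x)\ge0$, constants $r=r(x)>0$, $c=c(x)>0$, and entire solutions
$U=U_{x,R}$ with
$$
 \|u(Rx+\cdot)-U\|_{C^2(|z|\le rR)}=O(e^{-cR}).
$$
If $K=0$, then $U\equiv\pm\pi$. If $K\ge1$, then $U$ is as in
Proposition~\ref{prop.gauss}, and the weights and mutual distances of
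its $2K$ atoms are all $e^{o(R)}$. In this case the gradients of
$\log\cos(u(Rx+\cdot)/2)$ and of $\log\cos(U/2)$ also differ by
$O(e^{-cR})$ on $|z|\le rR$.
\end{thm}

\begin{proof}
The functions $x\mapsto\min\{1,h_k(Rx)/R\}$, $0\le k\le k_0$, are
$1$-Lipschitz on $T$. Choose a subsequence along which they converge.
Let $K(x)$ be the least $k$ for which the limit is positive at $x$. It
exists by Lemma~\ref{lem.predict}. Then
$$
 t_k(Rx)=e^{o(R)}\quad(0\le k<K),\qquad
 \delta:=t_K(Rx)\le e^{-cR}.
$$
By (\ref{eq.h}), $t_K(Rx+z)\le\delta e^{2|z|}$. If $K=0$, this shows
that $u(Rx+z)$ is exponentially close to $\pm\pi$ for $|z|\le rR$ with
$r$ small.

If $K\ge1$, take $b_k^\circ=a_k(Rx)$ for $k<K$, and
$b_K^\circ=a_K(Rx)/|a_K(Rx)|$. The derivative of $a_k$ in a unit
direction $e$ is $\frac12t_k(ea_{k+1}-\bar ea_{k-1})$. Integrating along
rays, we first get $|a_{\pm K}(Rx+z)-b_{\pm K}|\le\delta e^{2|z|}$. Then
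Gronwall's inequality gives
$$
 |a_k(Rx+z)-b_k(z)|\le\delta e^{3|z|},\qquad |k|\le K .
$$
For small $r$, this is exponentially small on $|z|\le2rR$. The bound on
$u-U$ follows because $\arcsin$ is H\"older continuous, and elliptic
estimates give the bound in $C^2$. The last assertion follows from
$D\log\cos(u/2)=-a_0a_1$.

Finally, $\tau_{2K}(0)$ is a product of powers of the numbers $t_k(Rx)$,
$0\le k<K$, and so equals $e^{o(R)}$. By (\ref{eq.heine}), it is also
the product of all the weights and all the squared distances of the
atoms. Each factor is at most $4$, so each is $e^{o(R)}$.
\end{proof}

\section{Solutions on large tori}\label{sec:4}

We recall the results of Y.~Liu and J.~Wei \cite{lw}. For pairwise
non-parallel unit vectors $\xi_1,\dots,\xi_K$ and phases
$\eta_j=z\cdot\xi_j+\mbox{const}$, Hirota's solution of (\ref{eq.sg}) is
\begin{equation}\label{eq.hirota}
 U=4\arctan\frac{f_1}{f_0}-\pi,\qquad
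 f_\iota=\sum_{\#S\equiv\iota\ ({\rm mod}\ 2)}\ \prod_{j\in S}e^{\eta_j}
 \prod_{\{i,j\}\subset S}\frac{|\xi_i-\xi_j|^2}{|\xi_i+\xi_j|^2},
\end{equation}
where $S$ runs over the subsets of $\{1,\dots,K\}$.

\smallskip\noindent
(L1) Every solution with $2K$ ends has this form, and its ends are
orthogonal to the $\xi_j$ (see also \cite{ww}).
\\
(L2) The Morse index of $U$ on $\R^2$ is $K(K-1)/2$.
\\
(L3) Every bounded solution of $\Delta\phi+\phi\cos U=0$ is a linear
combination of $\partial_{\eta_1}U,\dots,\partial_{\eta_K}U$.

\smallskip
This section is devoted to the following theorem.

\begin{thm}\label{thm.index}
Let $u_R$ satisfy (\ref{eq.energy}). After passing to a subsequence,
there are distinct simple closed geodesics $\gamma_1,\dots,\gamma_n$ in
$T$, with primitive period vectors $v_1,\dots,v_n$, such that the
following hold.
\\
(i) The measures $R\cos^2(u_R(Rx)/2)\,dx$ converge weakly to twice the
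length measure on $\gamma_1\cup\dots\cup\gamma_n$.
\\
(ii) $\sum_jv_j\in2\Lambda$, and $\liminf E(u_R)/(8R)\ge\sum_j|v_j|$.
\\
(iii) For all large $R$,
$$
 \ind u_R+\nul u_R\le n+A,\qquad A=\sum_{i<j}|\det(v_i,v_j)|/|T|.
$$
\end{thm}

\begin{rem}
(a) No bound on the index is assumed. Under such a bound, convergence to
closed geodesics with some multiplicities was proved in \cite{cm} on
every closed surface.

\noindent
(b) The number $A$ counts the crossings of the geodesics, a point on $K$
of them being counted $K(K-1)/2$ times. An upper bound for index plus
nullity at a smooth limit of multiplicity one was obtained in
\cite{cm3}. Assertion (iii) is its analogue for a limit with crossings.
\end{rem}

We prove the theorem in a series of lemmas. We start from the
subsequence of Theorem~\ref{thm.approx}, and pass to further
subsequences finitely many times without comment. By the ball at $x$ we
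mean the ball of radius $r(x)$ about $x$ in $T$. Its radius may be
decreased when convenient.

\begin{lem}\label{lem.lines}
The measures in (i) converge to twice the length measure on finitely
many closed geodesics, with positive integer multiplicities. In the ball
at $x$, these geodesics are the $K(x)$ lines through $x$ orthogonal to
the limits of the atoms $\pm\xi_j$ of $U_{x,R}$.
\end{lem}

\begin{proof}
Let $\xi_j\to\xi_j^\infty$. All the coefficients in (\ref{eq.heine}) are
$e^{o(R)}$. Hence, locally uniformly in $\zeta\in\R^2$,
$$
 R^{-1}\log\tau_K(R\zeta)\to\sum_{j=1}^K|\zeta\cdot\xi_j^\infty|.
$$
Taking the Laplacian in $\zeta$, and using (\ref{eq.tau}) and
Theorem~\ref{thm.approx}, we obtain the assertion in the ball at $x$.
Cover $T$ by finitely many such balls. Each line continues from ball to
ball with constant multiplicity. It closes up because the total length
is finite.
\end{proof}

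\begin{lem}\label{lem.one}
All the multiplicities equal one. In particular, assertion (i) holds.
\end{lem}

\begin{proof}
Suppose that a geodesic $\gamma(s)$, parametrized by arc length, has
multiplicity $m\ge2$. Let $e$ be its tangent and $\nu$ a unit normal.
For small $\varepsilon>0$, set
$$
 S(s)=\bigl(e\cdot\nabla\log\cos(u/2)\bigr)
      \bigl(R(\gamma(s)-\varepsilon\nu)\bigr).
$$
Let $x=\gamma(s_0)$, and let $s<s'$ be different from $s_0$ and such
that $\gamma([s,s'])$ lies in the ball at $x$. We claim that
$S(s')>S(s)$ if $\varepsilon$ is small and then $R$ is large. The closed
curve $\gamma$ can be divided into finitely many such arcs, so the claim
contradicts the periodicity of $S$.

Let $J$ be the set of the $m$ atoms of $U_{x,R}$ which tend to $\nu$.
Put $\zeta=(s-s_0)e-\varepsilon\nu$. For $\xi\in\pm J$, the limit of
$\zeta\cdot\xi$ is $\mp\varepsilon$. For the other atoms, it exceeds
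$\varepsilon$ in absolute value if $\varepsilon$ is small. Let $I_s$ be
the set of the $K$ atoms for which this limit is positive. At
$z=R\zeta$, up to a relative error $O(e^{-cR})$, the sum $\tau_K$
reduces to the term $I_s$. Likewise $\tau_{K+1}$ reduces to the terms
$I_s\cup\{\xi\}$, $\xi\in J$. By the second identity in (\ref{eq.tau})
and Theorem~\ref{thm.approx},
$$
 S(s)=\sum_{\xi\in J}(e\cdot\xi)P_s(\xi)+O(e^{-cR}),\qquad
 P_s(\xi)=\mbox{const}\cdot m_\xi\,e^{R\zeta\cdot\xi}
 \prod_{\xi'\in I_s}|\xi-\xi'|^2,
$$
where $P_s$ is normalized to be a probability on $J$. The same holds for
$s'$. Since all the atoms in $J$ have the same limit, the numbers
$P_s(\xi)$ and $P_{s'}(\xi)$ are $e^{o(R)}$.

Near $\nu$, use $y=e\cdot\xi$ as a coordinate on the circle. The atoms
in $I_s$ and $I_{s'}$ stay away from $\nu$. Therefore
$$
 \log\bigl(P_{s'}/P_s\bigr)=R(s'-s)\,y+g_R(y),
$$
with $g_R$ Lipschitz uniformly in $R$. For two atoms $y<y'$ of $J$ and
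large $R$, it follows that
$P_s(y')P_{s'}(y)\le e^{-(y'-y)}P_s(y)P_{s'}(y')$. Hence the difference
of the means of $P_{s'}$ and $P_s$ is
\begin{align*}
 &\sum_{y<y'}(y'-y)\bigl\{P_s(y)P_{s'}(y')-P_s(y')P_{s'}(y)\bigr\}\\
 &\qquad\ge\sum_{y<y'}(y'-y)\bigl(1-e^{-(y'-y)}\bigr)P_s(y)P_{s'}(y').
\end{align*}
The last sum is nonempty, and it is $e^{o(R)}$ because the distances
between atoms are $e^{o(R)}$. It dominates the errors $O(e^{-cR})$,
which proves the claim.
\end{proof}

We prepare some notation for the remaining steps. Call $x$ a vertex if
$K(x)\ge2$. Fix a finite cover of $T$ by balls in which every vertex is
the center of one ball and lies in the closure of no other. By
Proposition~\ref{prop.gauss}(iii) and (L1), each nonconstant
$U=U_{x,R}$ has the form (\ref{eq.hirota}). By Lemma~\ref{lem.one}, the
limits of its directions $\xi_j$ are pairwise non-parallel. We label its
phases by the geodesics $\gamma_j$ through $x$.

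Divide $f_0$ and $f_1$ by $\prod_j(1+e^{\eta_j})$. They become
nonnegative polynomials in the variables
$e^{\eta_j}/(1+e^{\eta_j})\in[0,1]$, and their sum is bounded below.
Thus $U$ is a smooth function on the closed cube, with bounds uniform in
$R$. On each face it reduces, up to sign, to a function
(\ref{eq.hirota}) of the remaining phases, shifted by bounded constants.
In particular,
\begin{equation}\label{eq.decay}
 |\partial_{\eta_j}U|+|\partial_{\eta_j}^2U|\le Ce^{-|\eta_j|},\qquad
 |\partial_{\eta_i}\partial_{\eta_j}U|\le Ce^{-|\eta_i|-|\eta_j|}
 \quad(i\ne j).
\end{equation}
By Lemma~\ref{lem.lines}, each line $\{\eta_j=0\}$ passes within $o(R)$
of the center. Away from the vertices, at a distance of order $R$ from
them, $U$ is exponentially close near this line to
$\pm H(\eta_j+\mbox{const})$.

For any points $z_R\in T_R$, a subsequence of $u(z_R+\cdot)$ converges
locally smoothly. We call the limit $U_\infty$ a local limit. It is
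$\pm\pi$, or, up to sign, a solution (\ref{eq.hirota}) whose phases are
those which stay bounded at $z_R$.

In the balls at the vertices, consider the crossing points
$\{\eta_i=\eta_j=0\}$, regarded as points of $T_R$. There are $A$ of
them, counted with multiplicity. We may assume that each mutual distance
is bounded or tends to infinity. Group together the points at bounded
distance, choose one from each group, and call it a node. If the local
limit at a node has $K'$ phases, then the group consists of the
$K'(K'-1)/2$ crossings of these phases. By (L2),
\begin{equation}\label{eq.nodes}
 \mbox{the indices of the local limits at the nodes add up to }A .
\end{equation}
If the distance from $z_R$ to the nodes tends to infinity, then
$U_\infty$ has at most one phase, and so is stable.

\begin{lem}\label{lem.parity}
Assertion (ii) holds.
\end{lem}

\begin{proof}
Along every closed arc of $\gamma_j$ without vertices, $u$ is
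exponentially close to a one-dimensional solution $\pm H$. Such a
solution has energy $8$ per unit length, which gives the inequality.
Off the geodesics, $u(Rx)$ tends to $\pm\pi$, and the sign changes
across each arc. Hence a generic closed curve crosses the geodesics an
even number of times. This means that $\det(\sum_jv_j,w)/|T|$ is even
for every $w\in\Lambda$, that is, $\sum_jv_j\in2\Lambda$.
\end{proof}

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $L$ on $T_R$.

\begin{lem}\label{lem.negative}
$\liminf_{R\to\infty}\lambda_{A+1}\ge0$.
\end{lem}

\begin{proof}
Fix $\delta>0$. For every large $\rho$ and then large $R$, there is a
partition of unity $\sum\chi_i^2=1$ on $T_R$ with
$\sum|\nabla\chi_i|^2\le\delta$, of the following kind. Each node has
one $\chi_i$, equal to $1$ within distance $\rho$ of the node and
supported within distance $2\rho$. The supports of the other $\chi_i$
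have diameters bounded in terms of $\delta$ only.

Take $\rho$ large, and then $R$ large. On each support of the second
kind, $\cos u$ is within $\delta$ of the cosine of a stable solution.
Otherwise we would find an unstable local limit far from the nodes. On
the support belonging to a node, $\cos u$ is within $\delta$ of the
cosine of the local limit there. Now
$$
 \langle L\phi,\phi\rangle
 =\sum_i\langle L\chi_i\phi,\chi_i\phi\rangle
  -\int\sum_i|\nabla\chi_i|^2\phi^2 .
$$
By (\ref{eq.nodes}), this is at least $-2\delta\|\phi\|_2^2$ on a
subspace of codimension at most $A$.
\end{proof}

It remains to count the nonpositive eigenvalues which tend to zero. For
this we construct one approximate zero mode for each geodesic.

Fix $j$, and orient the vectors $\xi_j$ of the balls along $\gamma_j$ so
that they tend to the same normal. Where two of these balls overlap near
$\gamma_j$, both approximations are exponentially close to $u$ and to
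one-dimensional solutions. So their vectors $\xi_j$ agree up to
$O(e^{-cR})$. Also both functions $\partial_{\eta_j}U$, with the
corresponding choice of sign, equal $\xi_j\cdot\nabla u$ up to
$O(e^{-cR})$ in $C^1$. We glue these functions by a partition of unity
at scale $R$, and cut off at a distance $\varepsilon R$ from
$R\gamma_j$, with $\varepsilon$ small. The resulting function $\Psi_j$
agrees with $\pm\partial_{\eta_j}U$ in each ball up to $O(e^{-cR})$ in
$C^1$, and
\begin{equation}\label{eq.psi}
 L\Psi_j=O(e^{-cR}),\qquad \|\Psi_j\|_{L^2(T_R)}=O(\sqrt R).
\end{equation}

Lift $\Psi_j$ to a single strip in the plane. Choose one of the vectors
$\xi_j$, put $y=z\cdot\xi_j$, and let $s$ be the orthogonal coordinate.
The integral in $y$ of a function on the strip which is invariant under
$Rv_j$ is periodic in $s$, with a period $\ell_j$ of order $R$. Let
$d_j(s)$ be the distance from $s$ to the $s$-coordinates of the nodes at
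which the phase $\eta_j$ stays bounded. We put $d_j=\infty$ if there is
no such node. Since $\partial_s\eta_j=O(e^{-cR})$, (\ref{eq.decay})
gives
\begin{equation}\label{eq.ds}
 \int|\partial_s\Psi_j|\,dy\le Ce^{-cd_j(s)}+O(e^{-cR}).
\end{equation}

\begin{lem}\label{lem.small}
Assertion (iii) holds.
\end{lem}

\begin{proof}
Suppose that $\lambda_{A+n+1}\le0$ along a subsequence. By
Lemma~\ref{lem.negative}, the eigenvalues
$\lambda_{A+1},\dots,\lambda_{A+n+1}$ are nonpositive and tend to zero.
We may assume that one of the following two cases occurs.

\smallskip\noindent
Case 1: $R^2\lambda_{A+1}\le-c$. Let $\phi$ be an eigenfunction for
$\lambda_{A+1}$, and put $\kappa=|\lambda_{A+1}|^{1/2}$.
\\
Case 2: $R^2\lambda_{A+1}\to0$. Let $\phi$ be a nonzero combination of
the $n+1$ eigenfunctions which is orthogonal to
$\Psi_1,\dots,\Psi_n$, and put $\kappa=0$.

\smallskip
Normalize $\max|\phi|=1$, and write $L\phi=-\kappa^2\phi+\psi$. In
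Case~1, $\psi=0$. In Case~2, we have $\langle L\phi,\phi\rangle\le0$ and
$-\cos u=1-2t_0$, so that $\|\phi\|_2^2\le2\int t_0=O(R)$. Thus
$\|\psi\|_2=o(R^{-3/2})$ in both cases.

For each $j$, set
\begin{gather*}
 F=\int\phi\Psi_j\,dy,\qquad
 \beta=2\int\phi\,\partial_s\Psi_j\,dy,\\
 q=\int(\Psi_j\partial_s\phi-\phi\,\partial_s\Psi_j)\,dy .
\end{gather*}
These are periodic functions of $s$. By Green's identity and
(\ref{eq.psi}),
\begin{equation}\label{eq.ode}
 F'=q+\beta,\qquad q'=\kappa^2F+\epsilon,\qquad
 \int_0^{\ell_j}|\epsilon|\,ds=o(1/R).
\end{equation}

We first examine local limits. If $u(z_R+\cdot)\to U_\infty$, then a
subsequence of $\phi(z_R+\cdot)$ converges locally uniformly to a
bounded solution $\phi_\infty$ of the linearized equation. If
$U_\infty=\pm\pi$, this equation is $\Delta\phi_\infty=\phi_\infty$, and
so $\phi_\infty=0$. Otherwise, by (L3),
$\phi_\infty=\sum_i\sigma_i\partial_{\eta_i}U_\infty$.

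Suppose that $\eta_j$ is a phase of $U_\infty$. Then
$\Psi_j(z_R+\cdot)\to\pm\partial_{\eta_j}U_\infty$. By (\ref{eq.decay})
and dominated convergence, the translates of $F$ and $\beta$ converge to
the functions $F_\infty$ and $\beta_\infty$ formed from these limits. We
have $F_\infty'=q_\infty+\beta_\infty$, where $q_\infty$ is constant and
$\beta_\infty$ is integrable. At both ends of the line $\{\eta_j=0\}$,
the function $\partial_{\eta_j}U_\infty$ tends to a translate of
$\pm H'$, and the other $\partial_{\eta_i}U_\infty$ tend to zero. Hence
\begin{equation}\label{eq.ends}
 F_\infty(+\infty)=F_\infty(-\infty)=\pm8\sigma_j .
\end{equation}
It follows that $q_\infty=0$ and $\int_{\R}\beta_\infty\,ds=0$.

Apply this at each of the finitely many nodes, and use (\ref{eq.ds})
between them. Choose the origin of $s$ so that $d_j(0)\to\infty$. Then
$B(s)=\int_0^s\beta$ satisfies
$$
 |B(s)|\le o(1)+Ce^{-cd_j(s)}\quad(0\le s\le\ell_j),\qquad
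 B(\ell_j)=o(1).
$$
Put $\tilde B(s)=B(s)-sB(\ell_j)/\ell_j$ and $G=F-\tilde B$. Both are
periodic, $\tilde B$ obeys the same bound as $B$, and by (\ref{eq.ode})
$$
 G''-\kappa^2G=\kappa^2\tilde B+\epsilon .
$$
In Case~1, the kernel of $\kappa^2(\kappa^2-\partial_s^2)^{-1}$ on the
circle of length $\ell_j$ is a probability density bounded by
$\kappa/2+1/\ell_j=o(1)$. The contribution of $\tilde B$ to $G$ is
therefore $o(1)$. Since $\kappa\ge c/R$, so is that of $\epsilon$. In
Case~2, $G''=\epsilon$, so the oscillation of $G$ is $o(1)$. The mean of
$F$ vanishes by the choice of $\phi$, and the mean of $\tilde B$ is
$o(1)$. In both cases $\max|G|\to0$, and we conclude that, for every
$j$,
\begin{equation}\label{eq.F}
 |F(s)|\le o(1)+Ce^{-cd_j(s)} .
\end{equation}

Finally, take $z_R$ with $|\phi(z_R)|=1$. Then $\phi_\infty\ne0$, so
$U_\infty$ is not constant and some $\sigma_j$ is nonzero. For this $j$,
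(\ref{eq.F}) gives $F_\infty(\pm\infty)=0$, which contradicts
(\ref{eq.ends}).
\end{proof}

Lemmas~\ref{lem.one}, \ref{lem.parity} and \ref{lem.small} prove
Theorem~\ref{thm.index}. This also completes the proof of
Theorem~\ref{thm.width}.

\end{document}
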